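\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\OBA}{\texttt{OBA}}
\newcommand{\Fit}{\texttt{Fit}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbb{E}}

\title{\textbf{Near-Optimal Online Load Balancing\\ for Random Order Arrivals}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assigning jobs to $m$ unrelated machines so as to minimize the maximum load is
one of the basic problems of online computation. When an adversary orders the
jobs, the optimal competitive ratio is $\Theta(\log m)$. When they arrive in a
random order, the best known bounds are $\Omega(\sqrt{\log m})$ and
$O(\log m/\log\log m)$, both due to Im, Kumar, Li, Petety and Purohit (2024).

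We show that the lower bound has the right exponent. We give a polynomial time
algorithm that is $O(\sqrt{\log m}\cdot\log\log m)$-competitive for arbitrary
unrelated machines. For graph balancing, the special case in which the lower
bound was proved, our algorithm is $O(\sqrt{\log m})$-competitive, which is
optimal up to a constant factor.

Like the mechanism of Feldman and Gonen for online markets, the algorithm begins
with a short observation phase. After this phase it follows, with a safety margin,
a schedule computed for the jobs seen so far. The jobs that are not handled in
this way form a very sparse random set, and we prove that a greedy rule schedules
this set well despite its correlations.

\medskip\noindent\textbf{Keywords:} Online load balancing, unrelated machines,
graph balancing, random order model
\end{abstract}

\section{Introduction}

In online load balancing, jobs arrive one at a time, and each must be placed
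immediately and permanently on one of $m$ machines. The machines are
\emph{unrelated}, meaning that the size of a job may depend arbitrarily on the
machine that receives it. The goal is to minimize the maximum load. For an
adversarial arrival order the optimal competitive ratio has been known since the
1990s to be $\Theta(\log m)$~\cite{AAFPW97,ANR95}.

A random arrival order lets the algorithm learn from the past. This is known to
remove the logarithmic loss when every job is tiny compared to the optimal
makespan~\cite{GM16,M17}. For general jobs the value of a random order has remained
unclear. Im et al.~\cite{IKLPP24} gave an $O(\log m/\log\log m)$-competitive
algorithm and a lower bound of $\Omega(\sqrt{\log m})$. The lower bound holds
already for \emph{graph balancing}, where every job has unit size and can run on at
most two machines. To the best of our knowledge, this nearly quadratic gap was
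open both for general instances and for general graphs.

In this work we close the gap for graph balancing, and we close it up to a factor
of $\log\log m$ in general. We use an observation phase, as does the Observe and Price Mechanism
of Feldman and Gonen~\cite{FG16}, which maximizes gain from trade in an online
advertising market. That mechanism gives up a short random prefix of its input and
uses the optimum of the observed market, with a safety margin, as a guide for the
rest. The imbalance that remains is charged to a small random part of the input,
and the length of the prefix is tuned to balance the resulting losses.

Our algorithm uses a schedule of the jobs seen so far as its guide, rather
than a price. If the observation phase is a $2^{-L}$ fraction of the input,
then following the guide puts an expected load of $O(L)\cdot\OPT$ on each machine.
A constant factor margin on top of this is exceeded with probability
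$2^{-\Omega(L)}$. A scheduler, unlike a market, cannot discard the observed jobs or
the jobs that exceed the margin. However, each job is one of these \emph{leftover}
jobs with probability only $2^{-\Omega(L)}$, and we show that such a sparse set can
be scheduled greedily with a load of roughly $(\log m)/L$ times the optimum. The
two costs meet at $L\approx\sqrt{\log m}$.

The main difficulty is that the leftover jobs are not an independent sample.
They come in groups, and the arrival order determines both the groups and the state
of the greedy rule. Most of our analysis is devoted to this dependence.

\subsection{Our Result}

We call our algorithm the Observe and Balance Algorithm (\OBA). It knows the numbers
of jobs and machines, and needs no estimate of the optimal makespan.

\begin{theorem}\label{thm:general}
For unrelated machines and a uniformly random arrival order, \OBA\ runs in
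polynomial time and is $O(\sqrt{\log m}\cdot\log\log m)$-competitive.
\end{theorem}

\begin{theorem}\label{thm:graph}
For graph balancing, \OBA\ (with different parameters) is
$O(\sqrt{\log m})$-competitive. Hence, the optimal competitive ratio for graph
balancing in a random order is $\Theta(\sqrt{\log m})$.
\end{theorem}

Both upper bounds hold in expectation and with probability at least $1-1/m$. The
lower bound in Theorem~\ref{thm:graph} is the result of~\cite{IKLPP24}.
Appendix~\ref{app:lower} contains a short proof of it, to confirm that it applies
when the number of jobs is known. We do not know whether the $\log\log m$ factor
in Theorem~\ref{thm:general} can be removed.

\subsection{Additional Related Work}

Treating each arrival as it is treated by a solution for the input seen so far,
and analyzing this rule backwards in time, is a technique of Kesselheim et
al.~\cite{KRTV13,KRTV14}. Lemma~\ref{lem:tail} is an argument of this kind. Our
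greedy rule is a variant of the rule of Azar, Naor and Rom~\cite{ANR95}, and its
analysis uses witness structures like those used for balanced
allocations~\cite{V03}. The size bound in Observation~\ref{obs:weights} uses the
harmonic charging familiar from greedy set cover.

Passing the jobs that overload a machine to a second, greedy stage is also the
approach of Lattanzi et al.~\cite{LLMV20} and of Li and Xian~\cite{LX21}. They
round online a given fractional schedule, and their overloads are caused by
independent coins of the algorithm. In our setting no good fractional schedule is
given, and the overloads are caused by the arrival order. Our way of replacing
independence by a bound on joint probabilities was suggested by the theorem of Park
and Pham~\cite{PP24}, although we do not use that theorem.

Finally, Bansal et al.~\cite{BPSS26} obtain a doubly logarithmic ratio for graph
balancing when the edges are drawn independently from a known graph. The lower
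bound of~\cite{IKLPP24} rules out such a ratio in our model.

\section{Model and Definitions}

There are $n$ jobs and $m$ machines. Job $j$ has size $s_{ji}\in(0,\infty]$ on
machine $i$, and $s_j=\min_i s_{ji}$ is finite. A schedule maps jobs to machines.
The load of a machine is the total size of its jobs, the makespan is the maximum
load, and $\OPT$ is the minimum makespan. Note that $s_j\le\OPT$ and
$\sum_j s_j\le m\cdot\OPT$. In graph balancing, every job has size $1$ on one or
two machines and size $\infty$ on the others.

The jobs arrive at times $1,\dots,n$ in a uniformly random order, and each job
reveals its sizes when it arrives. An algorithm is $c$-competitive if its expected
makespan is at most $c\cdot\OPT$ on every instance.

Logarithms are in base $2$, and we write $\Lambda=\lceil\log m\rceil$. We assume
throughout that $m$ exceeds a sufficiently large absolute constant. For smaller
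$m$, placing every job where it is smallest is $m$-competitive.

We use two known algorithms. Both are deterministic and run in polynomial time.
\begin{itemize}
\item The offline algorithm of~\cite{LST90} finds a schedule whose makespan is at
most twice the optimum.
\item The online algorithm of~\cite{AAFPW97} is $O(\log m)$-competitive for every
arrival order.
\end{itemize}

\subsection{Trimming of Sizes}

Whenever $s_{ji}>m\cdot s_j$, we replace $s_{ji}$ by $\infty$. This can be done
online. The symbol $\OPT$ continues to denote the original optimum.

\begin{observation}\label{obs:trim}
The trimmed instance has a schedule $o$ of makespan at most $2\cdot\OPT$.
\end{observation}
\begin{proof}
In an optimal schedule, move every job that uses a trimmed size to a machine on
which it is smallest. The old sizes of these jobs sum to at most $m\cdot\OPT$, so
their new sizes sum to at most $\OPT$.
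\end{proof}

The schedule $o$ is fixed from now on, and is used only in the analysis.

\subsection{Suggested Machines}

For a set $X$ of jobs, let $\pi_X$ be the schedule found by the algorithm
of~\cite{LST90} for $X$, with the trimmed sizes. Its makespan is at most
$4\cdot\OPT$. It is important that $\pi_X$ depends only on the set $X$, so the jobs
are given to that algorithm in the order of their identifiers. (If the jobs have no
identifiers, we draw random ones and condition on them.)

Let $X_t$ be the set of the first $t$ jobs. If job $j$ arrives at time $t$, then
its \emph{suggested machine} is $\pi(j)=\pi_{X_t}(j)$, and its \emph{suggested
size} is $s_{j,\pi(j)}$.

\section{Our Algorithm}

\OBA\ has two integer parameters, $L$ and $K$. For general instances we set
\[
L=\lceil\sqrt{\Lambda}\log\Lambda\rceil,\qquad
K=d\cdot\lceil 18\Lambda/L\rceil,\qquad\text{where } d=\lceil4\log\Lambda\rceil .
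\]
For graph balancing we set $L=\lceil\sqrt\Lambda\rceil$ and $K=36L$. In both cases
$K=O(\sqrt\Lambda)$, $K\le\Lambda$ and $5L\le\Lambda$. A job is \emph{observed} if
it arrives at a time $t\le2^{-L}n$.

\OBA\ keeps a separate procedure $\Fit(T)$ for every integer power $T$ of $2$,
which serves as a guess for the optimum. Each procedure has its own state and its
own random coins. An arriving job $j$ is offered to these procedures in increasing
order of $T$, starting with the smallest $T\ge s_j$, until one of them places it.

In $\Fit(T)$, a job is \emph{dust} if all its finite sizes are at most
$T/\Lambda^3$. Every machine has a \emph{small bin} and a \emph{large bin}, both
initially empty. The procedure also has a \emph{reserve}, described below.

\medskip\noindent\rule{\linewidth}{0.8pt}
\textbf{Procedure $\Fit(T)$}, when offered a job $j$ with suggested size $s$
\par\noindent\rule{\linewidth}{0.4pt}
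\begin{enumerate}
\item If $j$ is observed:
  \begin{enumerate}
  \item If $j$ is dust, pass it to a private copy of the algorithm
  of~\cite{AAFPW97}. Follow the choice of this copy, provided that its makespan
  is still at most $LT$.
  \item Otherwise, send $j$ to the reserve.
  \end{enumerate}
\item If $j$ is not observed:
  \begin{enumerate}
  \item If $s\le T/\Lambda$, put $j$ in the small bin of $\pi(j)$, provided that
  the current load of this bin is at most $5LT$.
  \item If $T/\Lambda<s\le T$, put $j$ in the large bin of $\pi(j)$, provided that
  the current load of this bin is at most $5LT$. If the load is larger, send $j$
  to the reserve.
  \end{enumerate}
\item If $j$ is still unplaced, put it on a machine on which it is smallest,
provided that the total size placed by this step remains at most $T$. Otherwise,
reject $j$.
\end{enumerate}
\noindent\rule{\linewidth}{0.8pt}

\paragraph{The reserve.}
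There is a \emph{shelf} $(i,a)$ for every machine $i$ and integer $a\ge0$ with
$2^a\le m^2$. Job $j$ \emph{fits} this shelf if $2^{-a-1}T<s_{ji}\le2^{-a}T$. The
shelf is \emph{narrow} if $2^a\le\Lambda^7$, and \emph{wide} otherwise.

The reserve has $K$ levels. At each level, a narrow shelf has $2^{a+1}$ slots and a
wide shelf has $\lceil2^a/\Lambda\rceil$ slots. A slot holds one job. When a job is
sent to the reserve, we find the lowest level that has a free slot on a shelf that
the job fits. The job takes a uniformly random such slot of this level, and runs on
the machine of that slot. If no level has such a slot, the job remains unplaced.

\medskip
We begin the analysis with a bound that holds for every guess, right or wrong.

\begin{observation}\label{obs:load}
$\Fit(T)$ never puts a load of more than $O(L)\cdot T$ on a machine. If
$T\ge m\cdot\OPT$, then it rejects no job.
\end{observation}
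\begin{proof}
Steps 1(a), 2(a) and 3 and the large bins contribute $O(L)\cdot T$ by their rules.
At one level of the reserve, a machine has $O(\log\Lambda)$ narrow shelves of load
at most $2T$ each, and $O(\Lambda)$ wide shelves of load at most $2T/\Lambda$ each.
Thus, the reserve contributes $O(K\log\Lambda)\cdot T=O(L)\cdot T$ for general
instances. In graph balancing the jobs fit only one shelf per machine, so the
reserve contributes at most $2KT=O(L)\cdot T$. The second claim follows from
Step~3, because $\sum_js_j\le m\cdot\OPT$.
\end{proof}

Let $T^*$ be the smallest power of $2$ that is at least $4\cdot\OPT$. The rest of
this section proves the following lemma.

\begin{lemma}\label{lem:main}
With probability at least $1-1/m$, $\Fit(T^*)$ rejects no job.
\end{lemma}

The lemma implies the upper bounds of Theorems~\ref{thm:general}
and~\ref{thm:graph}. If $\Fit(T^*)$ rejects no job, then no larger guess is used.
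Summing Observation~\ref{obs:load} over the guesses $T\le T^*$ then bounds the
makespan by $O(L)\cdot\OPT$. Moreover, no guess above $2m\cdot\OPT$ is ever used,
so the makespan is always $O(Lm)\cdot\OPT$. Hence, the expected makespan is
$O(L)\cdot\OPT$. Each job visits $O(\log(m\cdot\OPT/s_j))$ guesses, so the running
time is polynomial in the input length.

From now on $T=T^*$, and all terms refer to $\Fit(T^*)$. In particular, every
schedule $\pi_X$ has makespan at most $T$, and $o$ has makespan at most $T/2$.

\subsection{The Sparsity of the Leftover Jobs}

We call a job $j$ \emph{leftover} if it is observed, or if the following two
conditions hold:
\begin{itemize}
\item its suggested size exceeds $T/\Lambda$;
\item the unobserved jobs that arrived before $j$ and have the suggested machine
$\pi(j)$ have a total suggested size of more than $5LT$.
\end{itemize}
Every job sent to the reserve is leftover. We partition the leftover jobs into
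\emph{groups}. Each observed job is a group by itself, and the other leftover jobs
are grouped according to their suggested machines. The leftover jobs and their
groups are determined by the arrival order alone.

We expose this order backwards. Let $\mathcal F_t$ denote the identities of the
jobs arriving at times $t,\dots,n$. Then $\mathcal F_{t+1}$ determines $X_t$, and
given $\mathcal F_{t+1}$, the job arriving at time $t$ is uniform in $X_t$.

\begin{lemma}\label{lem:tail}
Let $b>0$. For every $t>2^{-L}n$, let $Y_t\in[0,1]$ be determined by
$\mathcal F_t$, and assume that $\bE[Y_t\mid\mathcal F_{t+1}]\le b/t$. Then
$\Pr[\sum_tY_t>5Lb]\le e^{-b(3L-2)}$.
\end{lemma}
\begin{proof}
Since $e^y\le1+2y$ on $[0,1]$, we have
$\bE[e^{Y_t}\mid\mathcal F_{t+1}]\le e^{2b/t}$. The sum of $1/t$ over
$2^{-L}n<t\le n$ is at most $L+1$. Therefore,
$\bE[\exp(\sum_tY_t)]\le e^{2b(L+1)}$, and Markov's inequality completes the proof.
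\end{proof}

The next lemma is our substitute for independence. Let $p=2\cdot2^{-L/2}$.

\begin{lemma}\label{lem:sparse}
For any $b$ distinct jobs, the probability that all of them are leftover and belong
to pairwise distinct groups is at most $p^b$.
\end{lemma}
\begin{proof}
Any $c$ given jobs are all observed with probability at most $2^{-Lc}$.

Next, fix $c\ge1$ jobs, and consider the event that they are all unobserved,
leftover and in distinct groups. Let $U_t$ be the set of suggested machines of
those among the $c$ jobs that arrive after time $t$. Let $Y_t$ be $1/T$ times the
suggested size of the job arriving at time $t$ if its suggested machine is in
$U_t$, and let $Y_t=0$ otherwise. The set $U_t$ and the schedule $\pi_{X_t}$ are
determined by $\mathcal F_{t+1}$, and this schedule puts a load of at most $T$ on
each machine. Hence, $\bE[Y_t\mid\mathcal F_{t+1}]\le|U_t|/t\le c/t$.

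Under the event in question, the $c$ suggested machines are distinct, and each of
them contributes more than $5L$ to $\sum_tY_t$. By Lemma~\ref{lem:tail}, the event
has probability at most $e^{-c(3L-2)}\le2^{-Lc}$.

Finally, there are $2^b$ ways to specify which of the $b$ jobs are observed. In
each of them, one of the two bounds above applies with $c\ge b/2$.
\end{proof}

\begin{lemma}\label{lem:event}
There is an event $\cE$ of probability at least $1-2m^{-3}$ which implies the
following:
\begin{enumerate}
\item[(i)] every group contains at most $\Lambda^2$ jobs;
\item[(ii)] Step 2(a) places every job that it handles;
\item[(iii)] Step 1(a) places every job that it handles.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a machine $i$. If the job arriving at time $t$ has suggested machine $i$ and
suggested size $s$, let $Y_t=\min\{1,\Lambda s/T\}$. Otherwise, let $Y_t=0$. Then
$\bE[Y_t\mid\mathcal F_{t+1}]\le\Lambda/t$. By Lemma~\ref{lem:tail}, we have
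$\sum_tY_t\le5L\Lambda$ except with probability $m^{-4}$.

When this inequality holds, at most $5L\Lambda\le\Lambda^2$ unobserved jobs are
suggested to $i$ with a size above $T/\Lambda$. The other unobserved jobs suggested
to $i$ have total size at most $5LT$. Applying this to every machine gives (i)
and~(ii).

Now consider the observed dust jobs that $o$ places on $i$. Each has size at most
$T/\Lambda^3$, and their expected total size is at most $2^{-L}T\le T/(6\Lambda)$.
By the Chernoff bound, which also holds for sampling without
replacement~\cite{H63}, the total exceeds $T/\Lambda$ with probability at most
$2^{-\Lambda^2}\le m^{-4}$. If this happens for no machine, then every set of
observed dust jobs has a schedule of makespan at most $T/\Lambda$. The algorithm
of~\cite{AAFPW97} then has makespan $O(T)\le LT$, which gives (iii).

We let $\cE$ be the event that none of these $2m$ failures occurs.
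\end{proof}

\subsection{The Competitive Ratio of \OBA}

Let $j$ be a job that is not dust. Because of the trimming,
$s_j>T/(m\Lambda^3)\ge T/m^2$. Thus, $j$ fits a shelf of machine $o(j)$, which we
call the \emph{home} of $j$. The greedy rule has the following property.

\begin{observation}\label{obs:greedy}
When a job is placed at a level $\ell\ge2$, its home is full at level $\ell-1$.
A job sent to the reserve remains unplaced only if its home is full at level $K$.
\end{observation}

It therefore suffices to show that the top level stays empty.

\begin{lemma}\label{lem:reserve}
The probability that $\cE$ occurs and some slot of level $K$ becomes occupied is at
most $2m^{-2}$.
\end{lemma}

Suppose that $\cE$ occurs and level $K$ stays empty. Since every suggested size is
at most $T$, Lemma~\ref{lem:event} and Observation~\ref{obs:greedy} show that
Steps 1 and 2 place every job offered to $\Fit(T)$. This proves
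Lemma~\ref{lem:main}, because $2m^{-3}+2m^{-2}\le1/m$.

We now prove Lemma~\ref{lem:reserve} for graph balancing. The general case needs an
additional idea, and is proved in Appendix~\ref{app:reserve}.

\begin{proof}[Proof of Lemma~\ref{lem:reserve} for graph balancing]
If $T\ge\Lambda^3$, then every job is dust, and the reserve is never used. Assume
that $T<\Lambda^3$. Then every machine has a single relevant shelf, with $2T$ slots
per level. The schedule $o$ places at most $T$ jobs on each machine.

Suppose that a job $j_K$ is placed at level $K$. We choose jobs
$j_{K-1},\dots,j_1$ such that $j_\ell$ is placed at level $\ell$ of the machine
$v=o(j_{\ell+1})$. By Observation~\ref{obs:greedy}, there are $2T$ candidates for
$j_\ell$.

Let $U$ be the set of suggested machines of the unobserved jobs chosen so far.
Call a candidate \emph{fresh} if it is observed or its suggested machine is not in
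$U$. We choose $j_\ell$ by the first applicable rule below, and we count $j_K$ as a
choice of type 1.
\begin{enumerate}
\item Choose a fresh candidate.
\item If $v\in U$, choose a candidate $j$ with $o(j)\notin U$.
\item Choose any candidate.
\end{enumerate}
Let $F$ be the number of choices of type 1. The jobs chosen in these steps belong
to distinct groups. Only these steps change $U$, so $|U|\le F$ at the end.

In a step of type 3, at least $T$ candidates $j$ have $o(j)\in U$. If $v\in U$,
this holds because rule 2 does not apply. If $v\notin U$, then the two machines of
each candidate are $v$ and its suggested machine, which is in $U$, and at most $T$
candidates have $o(j)=v$. Candidates at different levels are distinct, and $o$
places at most $FT$ jobs on the final set $U$. Hence, there are at most $F$ steps
of type 3.

A step of type 2 leads to a machine outside $U$, so it is never followed by another
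step of type 2. Since the first step has type 1, at most half of the steps have
type 2. It follows that $F\ge K/4$.

We now count the possible sequences, starting from the bottom. There are at most
$n\le mT$ options for $j_1$. Given $j_\ell$, there are at most two options for its
machine, and then at most $T$ options for $j_{\ell+1}$. There are at most $2^K$
options for the set of steps of type 1. By Lemma~\ref{lem:sparse}, the probability
that level $K$ is reached is at most
\[
mT\,(4T)^Kp^{K/4}\le m\Lambda^3\bigl(4\Lambda^3p^{1/4}\bigr)^K
\le m\Lambda^3\cdot2^{-LK/9}=m\Lambda^3\cdot2^{-4L^2}\le m^{-2}.\qedhere
\]
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:reserve}}\label{app:reserve}

For general instances a job may have up to $m$ machines to choose from, so there
are too many sequences for a plain union bound. We weight each sequence by a bound
on the probability of its random choices. To obtain such bounds, we construct at
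each level a small deterministic set of slots that are allowed to be crowded. We
then show that, outside these sets, every job with many options finds at least half
of them free.

In this appendix a job always means a job that is not dust. There are at most $m^3$
such jobs, because each has $s_j>T/m^2$ and $\sum_js_j\le mT$. Let $\Omega$ be the
set of slots of a single level, so that $|\Omega|\le m^4$. We write $(\ell,x)$ for
the copy of $x\in\Omega$ at level $\ell$. Let $A(j)\subseteq\Omega$ be the set of
slots on the shelves that $j$ fits. We also set $g=\Lambda^5$ and
$\theta=\Lambda^{-9}$.

Since $o$ has makespan at most $T/2$, the shelf $(i,a)$ is the home of at most $2^a$
jobs. This has two consequences.
\begin{itemize}
\item Every job $j$ with a narrow home can be given a set $P(j)$ of two
\emph{private} slots of its home, such that these sets are pairwise disjoint.
\item A wide shelf with $c$ slots is the home of at most $\Lambda c$ jobs. Note also
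that $c\ge\Lambda^6\ge2g$.
\end{itemize}

We call level $\ell$ a \emph{key level} if $d$ divides $\ell$. Let $p_\ell=p$ for
key levels, and $p_\ell=1$ for the other levels. We now define, by induction on
$\ell$, a set $H_\ell\subseteq\Omega$ and a function
$q_\ell\colon\Omega\to\mathbb R_{\ge0}$. None of these objects is random. Let
$H_0=\Omega$ and $q_0\equiv1$.

For $\ell\ge1$, job $j$ is \emph{supported} at level $\ell$ if one of the following
holds:
\begin{itemize}
\item its home is narrow and $P(j)$ intersects $H_{\ell-1}$;
\item its home is wide and at least half of the slots of its home are in
$H_{\ell-1}$.
\end{itemize}
Every job is supported at level $1$. Define
\[
w_\ell(j)=\begin{cases}
p_\ell\sum_{y\in P(j)}q_{\ell-1}(y)&\text{if the home of $j$ is narrow},\\
p_\ell&\text{if the home of $j$ is wide and $j$ is supported at level $\ell$},\\
0&\text{otherwise}.
\end{cases}
\]
To construct $H_\ell$, start with $H=\varnothing$. As long as some $x\notin H$ obeys
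\begin{equation}\label{eq:add}
\sum_{j:\,x\in A(j)}\frac{w_\ell(j)}{|A(j)\setminus H|}>\theta ,
\end{equation}
add one such slot to $H$. Let $H_\ell$ be the final set. For $x\in H_\ell$ let
$q_\ell(x)=1$. For $x\notin H_\ell$ let
\[
q_\ell(x)=\sum_{j:\,x\in A(j)}\kappa_\ell(j)\,w_\ell(j),
\qquad\text{where}\qquad
\kappa_\ell(j)=\frac{g}{|A(j)\setminus H_\ell|}.
\]

\begin{observation}\label{obs:weights}
For every $\ell\ge1$ and $x\notin H_\ell$ we have $q_\ell(x)\le\Lambda^{-4}$.
Moreover, $\sum_xq_K(x)\le m^{-2}$, and in particular $H_K=\varnothing$.
\end{observation}
\begin{proof}
The first claim holds because~\eqref{eq:add} fails when the construction ends, and
$g\theta=\Lambda^{-4}$.

Let $Q_\ell=\sum_xq_\ell(x)$ and $W_\ell=\sum_jw_\ell(j)$. Private slots are
disjoint. If the jobs whose home is a given wide shelf are supported, then their
number is at most $2\Lambda$ times the number of slots of this shelf in
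$H_{\ell-1}$, and $q_{\ell-1}=1$ on these slots. Hence,
$W_\ell\le2\Lambda p_\ell Q_{\ell-1}$.

Sum~\eqref{eq:add} over all the additions to $H$. Each time a job $j$ contributes
to this sum, $|A(j)\setminus H|$ then drops by one. Its total contribution is thus
at most $(1+\ln|\Omega|)w_\ell(j)\le4\Lambda w_\ell(j)$. This gives
$\theta|H_\ell|\le4\Lambda W_\ell$, and so
\[
Q_\ell\le|H_\ell|+gW_\ell\le(4\Lambda^{10}+\Lambda^5)W_\ell
\le\Lambda^{12}p_\ell Q_{\ell-1}.
\]
Over $d$ consecutive levels, $Q_\ell$ is therefore multiplied by at most
$\Lambda^{12d}p\le2^{-L/3}$, since $d\log\Lambda=O(\log^2\Lambda)=o(L)$. As
$K/d\ge18\Lambda/L$, we get $Q_K\le m^4\cdot2^{-6\Lambda}\le m^{-2}$.
\end{proof}

A \emph{test set} of level $\ell\ge1$ is a set of the form $S\setminus H_\ell$ that
has at least $g$ slots, where $S$ is either a set $A(j)$ or the set of slots of a
wide shelf. There are at most $K(m^3+m^4)\le m^5$ test sets over all levels. A test
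set is \emph{violated} if at least half of its slots are occupied at its level.

For the analysis, we stop the reserve immediately after the first placement that
causes a violation. Until the final proof below, all placements refer to this
stopped process. In particular, each of them is made while no test set is violated.

\begin{observation}\label{obs:stopped}
The stopped process has the following properties.
\begin{enumerate}
\item[(i)] Let $x\in A(j)\setminus H_\ell$. Conditioned on the arrival order, the
coins of the other guesses and all earlier placements, the probability that $j$ is
placed at $(\ell,x)$ is at most $\kappa_\ell(j)$.
\item[(ii)] A job with a wide home that is placed at level $\ell$ is supported at
level $\ell$.
\end{enumerate}
\end{observation}
\begin{proof}
If $|A(j)\setminus H_\ell|<g$, then $\kappa_\ell(j)>1$. Otherwise,
$A(j)\setminus H_\ell$ is a test set, so more than half of its slots are free at
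level $\ell$. The probability in (i) is then at most
$2/|A(j)\setminus H_\ell|\le\kappa_\ell(j)$.

Part (ii) is immediate for $\ell=1$. For $\ell\ge2$, the home of the job is full at
level $\ell-1$ and no test set is violated. Hence, fewer than $g$ of its at least
$2g$ slots lie outside $H_{\ell-1}$.
\end{proof}

A \emph{chain} rooted at $(\ell,x)$ is a sequence
$(j_\ell,x_\ell),(j_{\ell-1},x_{\ell-1}),\dots,(j_u,x_u)$, with $1\le u\le\ell$ and
$x_\ell=x$, such that:
\begin{itemize}
\item $x_h\in A(j_h)\setminus H_h$ for every $h$;
\item for $h>u$, the home of $j_h$ is narrow and $x_{h-1}\in P(j_h)$;
\item $j_u$ is supported at level $u$.
\end{itemize}
The \emph{weight} of the chain is $\prod_{h=u}^{\ell}p_h\kappa_h(j_h)$. Its
\emph{key jobs} are the jobs $j_h$ for which $h$ is a key level. A family of chains
\emph{occurs} if all of its jobs are distinct, each $j_h$ is placed at $(h,x_h)$,
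and the key jobs of the whole family belong to pairwise distinct groups.

\begin{lemma}\label{lem:chains}
For $x\notin H_\ell$, the chains rooted at $(\ell,x)$ have total weight at most
$q_\ell(x)$. A fixed family of chains occurs with probability at most the product of
their weights.
\end{lemma}
\begin{proof}
We prove the first claim by induction on $\ell$. It suffices to show that the chains
starting with $(j,x)$ have total weight at most $\kappa_\ell(j)w_\ell(j)$.

If the home of $j$ is wide, this is the definition of $w_\ell(j)$. If it is narrow,
a chain may end at $j$ only when some $y\in P(j)$ lies in $H_{\ell-1}$, and this
option is paid for by $q_{\ell-1}(y)=1$. The chains that continue through a slot
$y\in P(j)\setminus H_{\ell-1}$ are paid for by $q_{\ell-1}(y)$, by induction.

For the second claim, we may assume that the jobs of the family are distinct. Let
$b$ be the number of key jobs. They must all be leftover and in distinct groups.
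This event depends only on the arrival order, and has probability at most $p^b$ by
Lemma~\ref{lem:sparse}.

Now condition on the arrival order and on the coins of the other guesses. This
fixes the sequence of jobs sent to the reserve. Applying
Observation~\ref{obs:stopped}(i) to the jobs of the family in their order of
arrival bounds the probability of the required placements by the product of the
factors $\kappa_h(j_h)$.
\end{proof}

The next lemma shows that occupied slots give rise to many chains.

\begin{lemma}\label{lem:extract}
Assume that $\cE$ occurs, and let $R$ be a set of slots outside $H_\ell$ that are
occupied at level $\ell$. Then there occurs a family of at least
$|R|/(2\Lambda^3)$ chains with distinct roots in $\{\ell\}\times R$.
\end{lemma}
\begin{proof}
Call a pair $(h,x)$ a \emph{node} if it is occupied and $x\notin H_h$. A node is
\emph{terminal} if its job is supported at level $h$.

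Let $(h,x)$ be a node that is not terminal, and let $j$ be its job. Then $h\ge2$,
and the home of $j$ is narrow by Observation~\ref{obs:stopped}(ii). The two slots
of $P(j)$ lie outside $H_{h-1}$, and they are occupied at level $h-1$ by
Observation~\ref{obs:greedy}. We make these two nodes the children of $(h,x)$.

Private slots are disjoint and a job is placed only once, so a node has at most one
parent. The slots of $R$ are thus the roots of disjoint binary trees, whose nodes
hold distinct jobs. Every path from a root to a terminal node is a chain.

We claim that each tree has such a path whose key jobs belong to distinct groups.
Descend from the root until reaching a terminal node or a key level. Suppose now
that the path has reached a node at a key level $h$.
\begin{itemize}
\item If the subtree of this node has a terminal node at one of the levels
$h,h-1,\dots,h-d+1$, we end the path there. This adds no further key job.
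\item Otherwise, the subtree has $2^d\ge\Lambda^4$ nodes at the key level $h-d$. The
path has at most $K\le\Lambda$ key jobs so far, and by Lemma~\ref{lem:event} their
groups contain at most $\Lambda^3$ jobs in total. We continue to a node whose job
lies outside these groups.
\end{itemize}
This proves the claim.

To build the family, pick a tree and such a path in it. Discard this tree, and
every tree that contains a job from the group of a key job of the path. Repeat until
no trees remain. Each round discards at most $\Lambda^3+1\le2\Lambda^3$ trees, and
the key jobs of all the chosen paths belong to distinct groups.
\end{proof}

We can now complete the argument, and we first recall the statement.

\medskip\noindent\textbf{Lemma~\ref{lem:reserve}.} \emph{The probability that $\cE$
occurs and some slot of level $K$ becomes occupied is at most $2m^{-2}$.}

\begin{proof}
Fix a test set $S$ of level $\ell$, and let $b=\lceil|S|/(4\Lambda^3)\rceil$. Since
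$|S|\ge\Lambda^5$, we have $b\ge10\Lambda$. If $\cE$ occurs and $S$ is violated in
the stopped process, then by Lemma~\ref{lem:extract} there occurs a family of $b$
chains with distinct roots in $\{\ell\}\times S$. By Lemma~\ref{lem:chains} and
Observation~\ref{obs:weights}, this has probability at most
\[
\binom{|S|}{b}\Lambda^{-4b}\le\Bigl(\frac{e|S|}{b\Lambda^4}\Bigr)^{b}
\le\Bigl(\frac{4e}{\Lambda}\Bigr)^{b}\le2^{-b}\le m^{-10}.
\]
There are at most $m^5$ test sets. Hence, the probability that $\cE$ occurs and the
process is stopped is at most $m^{-5}$.

If the process is never stopped, then it coincides with the real one. Suppose that
in this case $\cE$ occurs and a slot of level $K$ is occupied. Since
$H_K=\varnothing$, Lemma~\ref{lem:extract} shows that some chain rooted at level $K$
occurs. By Lemma~\ref{lem:chains} and Observation~\ref{obs:weights}, this has
probability at most $\sum_xq_K(x)\le m^{-2}$. Adding the two bounds proves the lemma.
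\end{proof}

\section{The Lower Bound}\label{app:lower}

The following result is due to Im et al.~\cite{IKLPP24}. We include a proof for
completeness and claim no novelty for it.

\begin{theorem}
Every randomized algorithm for graph balancing in a random order has competitive
ratio $\Omega(\sqrt{\log m})$, even if it knows $n$.
\end{theorem}
\begin{proof}
We view machines as vertices and jobs as edges. Fix $D$, and let $G_0$ be a single
vertex. For $1\le k\le D$, the root of the tree $G_k$ has $2^{D-c}$ children of
\emph{type} $c$ for every $0\le c<k$, and each child of type $c$ is the root of a
copy of $G_c$. Since $|G_{k+1}|=(1+2^{D-k})|G_k|$, the tree $G_D$ has at most
$2^{(D+1)^2}$ vertices. We may thus take $D=\Omega(\sqrt{\log m})$ and leave any
extra machines idle.

The instance is $G_D$ with uniformly random names for its vertices and edges. It
has a fixed number of jobs, and $\OPT=1$, since every edge can be placed on its
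lower endpoint.

Let $z$ be the root of $G_D$, and fix $c<D$. Among the edges from $z$ to children of
type at least $c$, the first to arrive leads to a child $v$ of type exactly $c$ with
probability at least $1/2$. Condition on this event and on $v$.

The subtree of $v$ is a copy of $G_c$. So is the tree formed by $z$ and its subtrees
of types below $c$. Exchange the names and the arrival times between these two
copies, using a fixed isomorphism. This map is a measure preserving involution that
respects the conditioning. It does not change what the algorithm sees up to and
including the arrival of the edge $zv$, but it exchanges the names of $z$ and $v$.

Hence, the algorithm places $zv$ on $z$ with conditional probability $1/2$.
Different values of $c$ give different edges, so the expected load of $z$ is at
least $D/4$.
\end{proof}

\end{document}
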